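\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Pol}{\mathscr{P}}
\newcommand{\Sm}{\mathscr{S}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Kk}{\mathbb{K}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Real}{\operatorname{Re}}
\newcommand{\ip}[2]{\left\langle #1,#2\right\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}{Example}

\begin{document}

\title{Elliptic free Stein kernels and strict comparison}
\author{Claude}
\date{Autonomous unpublished manuscript}

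\begin{abstract}
We show that two or more self-adjoint operators generate a simple $C^*$-algebra with a unique trace and strict comparison as soon as they have bounded conjugate variables or, more generally, a uniformly elliptic free Stein kernel. No rapid decay or smoothness is assumed, and boundedness cannot be relaxed even to exponential integrability. In particular, adding an arbitrarily small free semicircular family to an arbitrary tuple produces a selfless $C^*$-algebra. The proof also applies to pairs of subalgebras with a bounded liberation gradient.
\end{abstract}

\maketitle

\section*{Introduction}

\subsection*{Strict comparison}

The projections of a $\mathrm{II}_1$ factor are ordered by their traces. Blackadar \cite{Bla88} proposed a version of this property for $C^*$-algebras, in which projections are replaced by positive elements. A unital $C^*$-algebra has strict comparison with respect to a trace $\tau$ if
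$$d_\tau(a)<d_\tau(c)\quad\Longrightarrow\quad a\precsim c,$$
where $d_\tau$ is the trace of the support and $\precsim$ is Cuntz subequivalence. When $\tau$ is faithful, this forces the algebra to be simple and $\tau$ to be its only trace.

Strict comparison is hard to verify for the algebras of free probability. For $C^*_r(\mathbb F_2)$ it remained open until the work of Amrutam, Gao, Kunnawalkam Elayavalli and Patchell \cite{AGKP25}, who proved that this algebra is selfless in the sense of Robert \cite{Rob25}. Many more groups and reduced free products have been treated since \cite{HKR25,Oza25,FKOP25}, and Robert has shown that selflessness can in turn be recovered from strict comparison \cite{Rob26}.

\subsection*{Conjugate variables and rapid decay}

A non-commutative law often comes with no free product structure, but only with an integration by parts formula
$$\tau(\xi_i\,p(X))=\tau\otimes\tau(\partial_ip(X)),\qquad i=1,\dots,n,$$
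where $\xi_1,\dots,\xi_n$ are the conjugate variables of Voiculescu \cite{Voi98}. This is the case for free Gibbs states, and for the perturbation $X+\varepsilon S$ of any tuple $X$ by a free semicircular family. For the von Neumann algebra, the formula is enough. Dabrowski \cite{Dab10} proved that if $n\ge2$ and $\xi_i\in L^2$, then $W^*(X)$ is a factor without property $\Gamma$. Further indecomposability results, in particular for $W^*(X+\varepsilon S)$, were obtained by Dabrowski and Ioana \cite{DI16}.

The corresponding problem for $C^*(X)$ is to decide whether integration by parts alone implies simplicity, uniqueness of the trace, or strict comparison. The obstacle is that the formula is a statement about traces, whereas the operator norm depends on projections of arbitrarily small trace. The available criteria bridge this gap by assuming a rapid decay inequality. Amrutam, Jekel and Wasilewski \cite{AJW26} combined rapid decay with a spectral gap to prove that $q$-Gaussian $C^*$-algebras are simple and have a unique trace, and Klisse and Pagliero \cite{KP26} then proved that they are selfless. Rapid decay and Lipschitz conjugate variables are also the inputs for the $q$-Araki--Woods algebras in \cite{KLW26} and for the mixed $q$-Gaussian algebras in \cite{SG26}. Another route is to construct an isomorphism with the semicircular algebra, as in \cite{GS14} for potentials close to the quadratic one. To our knowledge, even the simplicity of $C^*(X+\varepsilon S)$ has not been established for general $X$.

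\subsection*{Elliptic kernels}

In this work we solve this problem. If $n\geq2$ and the conjugate variables are bounded operators, then $C^*(X)$ is simple, has a unique quasitrace and has strict comparison (Theorem \ref{main}). By Robert's results it is then selfless and has stable rank one. Boundedness is the exact threshold: for every convex increasing function $\Phi$ there is a tuple with $\tau(\Phi(|\xi_i|))<\infty$ whose $C^*$-algebra has a character (Proposition \ref{sharp}).

The formula may also have rough coefficients. It suffices that
$$\ip{p(X)}{\xi_i}=\sum_{j=1}^n\ip{\partial_jp(X)}{K_{ij}}$$
for bounded operators $\xi_i$ and a bounded matrix $K$ with $\Real K\geq\kappa>0$. Such a matrix is a free Stein kernel in the sense of Fathi and Nelson \cite{FN17}, and our assumption holds in particular if $\|K-1\|<1$ in operator norm. It is preserved when an arbitrary free tuple is added to $X$. We prove the same theorem for two subalgebras whose liberation gradient \cite{Voi99} is bounded. The case of a zero gradient gives a new proof of strict comparison for $C^*_r(\mathbb F_2)$.

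\subsection*{The hard edge}

The smallest singular value of a Gaussian matrix with proportionally more rows than columns stays away from zero \cite{BY93}, because the cokernel repels it. We show that this repulsion can be read off from integration by parts. If a rectangular matrix of smooth elements is not left invertible, then its derivative has no component in the cokernel along some vector of some representation (Proposition \ref{edge}). For exact kernels, identities of this kind go back to Mai, Speicher and Weber \cite{MSW17} and to Charlesworth and Shlyakhtenko \cite{CS16}. The point here is that an approximate kernel is enough, however small its trace. The test functions we use for this are Poisson kernels centered on the curves that appear in Biane's work \cite{Bia97}.

Strict comparison amounts to the left invertibility of a suitable rectangular matrix. Proposition \ref{edge} turns the failure of this norm estimate into an exact relation in the von Neumann algebra, which we rule out by inserting random phases, in the spirit of Popa \cite{Pop95}.

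\section{Definitions and Notation}

Throughout, $M$ is a von Neumann algebra with a faithful normal tracial state $\tau$, and $A\subset M$ is a separable, unital, weakly dense $C^*$-subalgebra. Representations of $A$ are unital and nonzero. Inner products are linear in the first variable, so that $\ip{a}{b}=\tau(b^*a)$ on $L^2(M)$.

\subsection{Ranks and comparison}

We write $\tr=\operatorname{Tr}\otimes\tau$ for the unnormalized trace on matrices over $M$, and $\rk g$ for the trace of the support projection of $|g|$. A self-adjoint element is \emph{diffuse} if its distribution has no atoms.

For $a,c\in(A\otimes\Kk)_+$ we write $a\precsim c$ if $a$ is a norm limit of elements $z^*cz$, and we put $d_\tau(a)=\rk a$. We say that $A$ has \emph{strict comparison} if $d_\tau(a)<d_\tau(c)$ implies $a\precsim c$. We shall use two elementary facts. If $h=h^*$ satisfies $h\le c$ in the unitization and $h_+\in A\otimes\Kk$, then $h_+\precsim c$, since $h_+^3\le h_+ch_+$. If $(a-\theta)_+\precsim c$ for all small $\theta>0$, then $a\precsim c$.

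\subsection{Free Stein kernels}

Let $X=(x_1,\dots,x_n)$ be a tuple of self-adjoint operators generating $M$. The free difference quotients $\partial_j$ are the derivations on $\C\langle t_1,\dots,t_n\rangle$, with values in its tensor square, such that $\partial_jt_j=1\otimes1$ and $\partial_jt_i=0$ for $i\ne j$. The bimodule structure is $a(p\otimes q)b=ap\otimes qb$. After evaluation at $X$, we regard $p\otimes q$ as the element $p\otimes q^{op}$ of $M\bar\otimes M^{op}$.

\begin{defi}
A matrix $K\in M_n(M\bar\otimes M^{op})$ is an \emph{elliptic free Stein kernel} for $X$ if $\Real K=\frac12(K+K^*)\geq\kappa$ for some $\kappa>0$, and there are $\xi_1,\dots,\xi_n\in M$ such that
$$\ip{p(X)}{\xi_i}=\sum_{j=1}^n\ip{\partial_jp(X)}{K_{ij}}$$
for all polynomials $p$ and all $i$.
\end{defi}

This is the identity defining free Stein kernels in \cite{FN17}, with the gradient of the potential replaced by an arbitrary bounded drift $\xi$. The identity matrix is an elliptic free Stein kernel exactly when $X$ has bounded conjugate variables.

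\subsection{The liberation gradient}

Let $B,C\subset M$ be unital $C^*$-subalgebras, and let $\delta$ be the derivation on their algebraic free product which vanishes on $B$ and satisfies $\delta c=c\otimes1-1\otimes c$ on $C$. Following \cite{Voi99}, we say that $(B,C)$ has a \emph{bounded liberation gradient} if there is $\xi\in M$ with $\ip{p}{\xi}=\tau\otimes\tau(\delta p)$ for all $p$ in the algebraic free product.

\subsection{Smooth elements}

Until the end of Section \ref{sec_comparison} we assume that one of the following holds.
\begin{itemize}
\item[(E)] $A=C^*(1,x_1,\dots,x_n)$ with $n\geq2$, and $X$ has an elliptic free Stein kernel.
\item[(L)] $A=C^*(B,C)$, each of $B$ and $C$ contains a diffuse self-adjoint element, and $(B,C)$ has a bounded liberation gradient.
\end{itemize}
In case (E), let $\Pol$ be the polynomial algebra and $\delta_j=\partial_j$. In case (L), let $\Pol$ be the algebraic free product, $n=1$, $\delta_1=\delta$ and $K=1\otimes1$. Omitting the evaluation map from the notation, we have in both cases
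\begin{equation}\label{stein}
\tau(\xi_i^*p)=\sum_{j=1}^n\tau\otimes\tau\big((\delta_jp)K_{ij}^*\big),\qquad p\in\Pol .
\end{equation}

Let $A\hat\otimes A$ be the projective tensor product, and let $\Sm$ be the closure of $\{(p,\delta_1p,\dots,\delta_np):p\in\Pol\}$ in $A\oplus(A\hat\otimes A)^n$. With the product given by the Leibniz rule, $\Sm$ is a Banach $*$-algebra, and \eqref{stein} extends to it by continuity. We denote an element of $\Sm$ by its first component $a$, and its other components by $\delta_ja$. Norms, spectra and ranks refer to the first component. We never need to know that it determines the others.

If $h\in M_k(\Sm)$ is self-adjoint, then
$$\delta_je^{\mathrm ith}=\mathrm i\int_0^te^{\mathrm ish}(\delta_jh)e^{\mathrm i(t-s)h}\,ds$$
has norm $O(|t|)$. By Fourier and Laplace transforms, $M_k(\Sm)$ therefore contains $f(h)$ for $f\in C_c^\infty(\R)$, and $h-z$ is invertible in $M_k(\Sm)$ for $z\notin\R$. Write $\varphi[s,t]=(\varphi(s)-\varphi(t))/(s-t)$ and $\varphi[t,t]=\varphi'(t)$. If $\varphi$ is a linear combination of functions $(t-z)^{-1}$ with $z\notin\R$, the Leibniz rule gives
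\begin{equation}\label{chain}
\delta_j\varphi(h)=\varphi[h\otimes1,1\otimes h^{op}]\,\delta_jh .
\end{equation}

Every $\omega\in M_{k\times m}(A\hat\otimes A)$ can be written as $\sum_lu_l\otimes w_l$, with columns $u_l\in A^k$, rows $w_l\in A^m$ and $\sum_l\|u_l\|\|w_l\|<\infty$. Given a representation $\pi$ of $A$ on $\Hh$ and vectors $v\in\Hh^m$, $\zeta\in\Hh$, we define the column
$$\omega(v,\zeta)=\sum_l\ip{\pi(w_l)v}{\zeta}u_l\in A^k .$$
For fixed $\omega$, these columns lie in a norm compact set as $\pi$ varies and $v,\zeta$ stay bounded. The Leibniz rule reads
\begin{equation}\label{leibniz}
\delta_j(b_1b_2)(v,\zeta)=\delta_jb_1(\pi(b_2)v,\zeta)+b_1\,\delta_jb_2(v,\zeta).
\end{equation}

\begin{lem}\label{xy}
There are self-adjoint $x,y\in\Pol$ such that $y$ is diffuse, $\delta_1y=0$, and either $\delta_1x=1\otimes1$, or $x$ is diffuse and $\delta_1x=x\otimes1-1\otimes x$.
\end{lem}
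\begin{proof}
In case (L), take diffuse elements $x\in C$ and $y\in B$. In case (E), take $x=x_1$ and $y=x_2$. To see that $x_2$ is diffuse, let $e$ be the kernel projection of $x_2-\lambda$ and let $\varphi_\theta(t)=\theta^2t/(t^2+\theta^2)$. As $\theta\to0$, the functions $\varphi_\theta$ tend to $0$ uniformly, while $\varphi_\theta[s,t]$ is bounded by $1$ and tends to the indicator function of $(0,0)$. Applying \eqref{stein} with $i=2$ to $\varphi_\theta(x_2-\lambda)$, we get
$$0=\Real\,\tau\otimes\tau((e\otimes e)K_{22}^*)\geq\kappa\,\tau(e)^2.\qedhere$$
\end{proof}

\section{Left invertibility of rectangular matrices}

We first construct the test functions. The right-hand side of \eqref{small} below will measure the repulsion exerted by the cokernel. The left-hand side will bound the drift and the interaction with the remaining singular values.

\begin{lem}\label{scalar}
Let $\nu$ be a finite symmetric measure on $\R$ with $\nu(\{0\})=0$, and let $\bar\nu$ be the sum of $\nu$ and an atom of mass $\alpha\geq0$ at the origin. Suppose that $\alpha>0$ or $0\in\supp\nu$. Then there is a sequence of odd functions $\varphi$, each a linear combination of functions $(t-z)^{-1}$ with $z\notin\R$, such that $\chi(t)=\varphi[0,t]$ is positive and
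\begin{equation}\label{small}
\int|\varphi|\,d\nu+\iint|\varphi[s,t]|\,d\nu(s)\,d\bar\nu(t)=o\left(\int\chi\,d\bar\nu\right).
\end{equation}
\end{lem}
\begin{proof}
If $\alpha>0$, take $\varphi(t)=\theta^2t/(t^2+\theta^2)$ with $\theta\to0$. Then $\int\chi\,d\bar\nu\geq\alpha$. Since $|\varphi|\le\theta$ and $|\varphi[s,t]|\le\theta/|s-\mathrm i\theta|$, the left-hand side tends to zero by dominated convergence.

Now let $\alpha=0$. For $\nu$-almost every $E$ we have $\limsup_{\rho\to0}\nu([E-\rho,E+\rho])/\rho>0$, and hence $\int(t-E)^{-2}d\nu(t)=\infty$. Let $E>0$ tend to zero through such points. For each of them choose $\eta>0$ so that $z=E+\mathrm i\eta$ satisfies
$$\int|t-z|^{-2}\,d\nu(t)=E^{-2},$$
and set
$$\varphi(t)=\frac1{|t-z|^2}-\frac1{|t+z|^2},\qquad\text{so that}\qquad\chi(t)=\frac{4E}{|t-z|^2|t+z|^2}.$$
The function $\varphi$ has the required form, since $|t-z|^{-2}=\eta^{-1}\operatorname{Im}(t-z)^{-1}$.

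Put $\epsilon=\int\frac{E}{E+|t|}\,d\nu(t)$, which tends to zero with $E$, and put $J=[-2E,2E]$. We have $\nu(J)\le3\epsilon$, and $|t-z|\geq(E+|t|)/3$ outside $J$. Therefore
$$\int_{\R\setminus J}\frac{d\nu(t)}{|t-z|^2}\le\frac{9\epsilon}{E^2},\qquad\int\frac{d\nu(t)}{|t-z|}\le\frac{3\epsilon+\sqrt{3\epsilon}}{E},$$
where we used the Cauchy--Schwarz inequality on $J$. Once $\epsilon\le1/18$, it follows that
$$\frac1{2E^2}\le\int_J\frac{d\nu(t)}{|t-z|^2}\le\frac{3\epsilon}{\eta^2}.$$
Thus $\eta\le E$, so $|t+z|^2\le10E^2$ on $J$, and $\int\chi\,d\nu\geq1/(5E^3)$.

On the other hand, $\int|\varphi|\,d\nu\le2/E^2$. The difference quotient of $|t-z|^{-2}$ is bounded by
$$\frac{1}{|s-z|\,|t-z|^2}+\frac1{|s-z|^2\,|t-z|}.$$
By the symmetry of $\nu$, this gives $\iint|\varphi[s,t]|\,d\nu\,d\nu\le4(3\epsilon+\sqrt{3\epsilon})/E^3$. Both bounds are $o(E^{-3})$.
\end{proof}

\begin{prop}\label{edge}
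Let $b\in M_{k\times m}(\Sm)$, and let $r\in M_k(M)$ be the projection onto $\ker b^*$. If $b^*b$ is not invertible, then there are a representation $\pi$ of $A$ on a Hilbert space $\Hh$ and a unit vector $v\in\Hh^m$ such that
$$r\,\delta_jb(v,\zeta)=0\qquad\text{for all $j$ and all }\zeta\in\Hh .$$
\end{prop}
\begin{proof}
Consider
$$H=\begin{pmatrix}0&b\\ b^*&0\end{pmatrix}\in M_{k+m}(\Sm).$$
Its kernel projection is $r\oplus r'$, where $r'$ is the kernel projection of $b$. We identify $r$ with $r\oplus0$. Let $\nu$ be the distribution of $H$ with respect to $\tr$, with the atom at zero removed, and let $\alpha=\tr r'$. The measure $\nu$ is symmetric, and Lemma \ref{scalar} applies because $b^*b$ is not invertible. Let $\varphi$ run through the resulting sequence, and put
$$\rho=\chi(|b|),\qquad\sigma=\tr\rho\geq\tfrac12\int\chi\,d\bar\nu .$$
Implicit constants below do not depend on $\varphi$.

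We work in the Hilbert space $\mathcal L=L^2(M)^k\otimes L^2(M)^m$, spanned by the tensors $u\otimes w$ of a column and a row. Matrices over $M$ act on it by outer multiplication. These actions commute with the normal right action of $M\bar\otimes M^{op}$ given by $(u\otimes w)\#(p\otimes q)=up\otimes qw$.

Let $U\in M_{k\times m}(\Sm)$ be the upper right corner of $\varphi(H)$, so that $\|U\|_1\le\int|\varphi|\,d\nu$. Fix a column $u$ and a row $w$ with entries in $\Pol$, and apply \eqref{stein} to $u^*Uw^*$. The left-hand side is $O(\|U\|_1)$, because $\xi_i$ is bounded. The terms in which the derivative falls on $u^*$ or $w^*$ are also $O(\|U\|_1)$, because $K$ is bounded. Hence
\begin{equation}\label{weak}
\sum_j\ip{\delta_jU\#K_{ij}^*}{u\otimes w}=o(\sigma).
\end{equation}

We compute $\delta_jU$ by \eqref{chain}, and split the result according to whether the first variable of $\varphi[s,t]$ is zero. Since $\chi$ is even, $\chi(H)$ is block diagonal with lower block $\rho$. So the part $s=0$ contributes $r(\delta_jb)\rho$ to the upper right corner. The remaining part is the upper right corner of $\Psi\,\delta_jH$, where
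$$\Psi=\varphi[H\otimes1,1\otimes H^{op}]\,\big(1_{\R\setminus\{0\}}(H)\otimes(1-r)^{op}\big).$$
The factor $1-r$ may be inserted because $r$ vanishes on the lower block. The $L^1$-norm of $\Psi$ with respect to $\tr\otimes\tr$ is the double integral in \eqref{small}. The contribution of $\Psi\,\delta_jH$ to \eqref{weak} is the trace of $\Psi$ against a bounded operator independent of $\varphi$, so it is $o(\sigma)$. Writing $\Theta_j=r\,\delta_jb$, we obtain
\begin{equation}\label{weak2}
\sum_j\ip{\Theta_j\rho\#K_{ij}^*}{u\otimes w}=o(\sigma).
\end{equation}

Next we use ellipticity. For any column $u$ and row $w$ over $M$ we have $\|u\otimes w\rho^{1/2}\|\le\|u\|_2\|w\|\sigma^{1/2}$. Hence $\|\Theta_i\rho^{1/2}\|=O(\sigma^{1/2})$. Moreover, $\Pol$ is dense in $L^2(M)$ and in $A$. So for each $\epsilon>0$ there are finite sums $\Omega_i$ of tensors with entries in $\Pol$, independent of $\varphi$, such that $\|(\Theta_i-\Omega_i)\rho^{1/2}\|\le\epsilon\sigma^{1/2}$. Since $\Real K\geq\kappa$,
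\begin{align*}
\kappa\sum_i\|\Theta_i\rho^{1/2}\|^2&\le\Real\sum_{i,j}\ip{\Theta_j\rho^{1/2}\#K_{ij}^*}{\Theta_i\rho^{1/2}}\\
&=\Real\sum_{i,j}\ip{\Theta_j\rho\#K_{ij}^*}{\Omega_i}+O(\epsilon\sigma)=o(\sigma)+O(\epsilon\sigma)
\end{align*}
by \eqref{weak2}. As $\epsilon$ is arbitrary, $\|\Theta_j\rho^{1/2}\|^2=o(\sigma)$ for every $j$.

Finally, let $\psi$ be a weak$^*$ cluster point of the states $\tr(\rho\,\cdot\,)/\sigma$ on $M_m(A)$. It is the vector state of a unit vector $v\in\Hh^m$, for some representation $\pi$ of $A$ on $\Hh$. If $\delta_jb=\sum_lu_l\otimes w_l$, then
$$\sigma^{-1}\|\Theta_j\rho^{1/2}\|^2=\sum_{l,l'}\tau(u_{l'}^*ru_l)\,\frac{\tr(\rho\,w_{l'}^*w_l)}{\sigma},$$
and the series converges uniformly in $\varphi$. In the limit we find that $\sum_lru_l\otimes\pi(w_l)v=0$ in $L^2(M)^k\otimes\Hh$. Pairing the second factor with $\zeta$ finishes the proof.
\end{proof}

\section{Strict comparison}\label{sec_comparison}

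We fix $x$ and $y$ as in Lemma \ref{xy}, and we denote by $M^{\mathcal U}$ the tracial ultrapower of $M$ along a free ultrafilter on $\mathbb N$.

\subsection{Random phases}

\begin{lem}\label{phases}
Let $M_0\subset M$ be a separable unital $C^*$-subalgebra and let $I$ be a finite set. There are unitaries $W_i^{(N)}\in\Sm$, for $i\in I$ and $N\geq1$, with $\delta_1W_i^{(N)}=0$ and the following property. Let $W_i\in M^{\mathcal U}$ be the unitaries defined by any subsequence. Then for every $z\in\T^I$, the families $(W_i)$ and $(z_iW_i)$ have the same joint $*$-distribution with $M_0$.
\end{lem}
\begin{proof}
It suffices to arrange that the trace of a word in the $W_i^{(N)}$, their adjoints and elements of $M_0$ tends to zero whenever its total degree in some $W_i^{(N)}$ is nonzero.

Split $1$ into spectral projections $p_1,\dots,p_N$ of $y$ of trace $1/N$. Let $V_i=\sum_k\omega_{ik}p_k$, where the $\omega_{ik}$ are independent and uniform on $\T$. Consider a word as above in the $V_i$, of length $\ell$ and with contractions as coefficients. Its trace has mean zero, because each $V_i$ may be multiplied by a phase without changing the joint law. Changing one $\omega_{ik}$ moves $V_i$ by at most $2/N$ in $L^1$, and so moves the trace by at most $2\ell/N$. By the Efron--Stein inequality, the variance is at most $4\ell^2|I|/N$. A diagonal argument over a countable dense set of words gives deterministic choices of the $V_i$ for which all these traces tend to zero.

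Now approximate $V_i$ within $1/N$ in $L^2$ by $W_i^{(N)}=\exp(\mathrm ih(y))$, with $h$ a real polynomial. This is an element of $\Sm$ annihilated by $\delta_1$.
\end{proof}

\begin{lem}\label{pencil}
Let $T_0,T_1$ belong to a tracial von Neumann algebra, with $T_0$ injective. If the trace of the kernel projection $e_z$ of $T_0+zT_1$ does not depend on $z\in\T$, then $T_0+T_1$ is injective.
\end{lem}
\begin{proof}
In the algebra of affiliated operators, $Q=T_0^{-1}T_1$ satisfies $Qe_z=-z^{-1}e_z$. Let $z_1,\dots,z_k$ be distinct. The operator $\prod_{l<k}(Q+z_l^{-1})$ vanishes on $\bigvee_{l<k}e_{z_l}$ and acts on $e_{z_k}$ as a nonzero scalar. So these two projections have zero intersection. By induction, the trace of $\bigvee_{l\le k}e_{z_l}$ is $k$ times that of $e_1$. This holds for every $k$, so $e_1=0$.
\end{proof}

\subsection{From ranks to invertibility}

\begin{prop}\label{complete}
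Suppose that $A$ has no representation of dimension less than $m$. If $f,g\in M_m(\Sm)$ satisfy $\rk f+\rk g>m$, then $g^*g+Y^*f^*fY$ is invertible for some $Y\in M_m(\Sm)$.
\end{prop}
\begin{proof}
Suppose that there is no such $Y$. Choose $\theta>0$ so small that $p=1_{[\theta,\infty)}(|g|)$ and $q=1_{[\theta,\infty)}(|f|)$ satisfy
$$\gamma:=\tr p+\tr q-m>0 .$$
Choose $g^+,f^+\in M_m(M)$ with $g^+g=p$ and $f^+f=q$. Let $M_0$ be the $C^*$-algebra generated by $A$ and the entries of $g^+$ and $f^+$.

\emph{Step 1: a relation for each $Y$.} Given $Y\in M_m(\Sm)$, apply Proposition \ref{edge} to the $2m\times m$ matrix $b=\binom{g}{fY}$, and let $r$, $\pi$, $v$ be as there. Let $e$ be the largest projection with $e\le q$ and $eY(1-p)=0$. Then $\tr e\geq\tr q-(m-\tr p)=\gamma$. The matrix $e\,(-Yg^+,\,f^+)$ annihilates $b$ from the left, since $-eYp+eqY=0$. It is therefore unchanged by right multiplication by $r$, and so it annihilates $\delta_1b(v,\zeta)$. By \eqref{leibniz} and $ef^+f=e$, this means that
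\begin{equation}\label{relation}
e\,\big[\delta_1Y(v,\zeta)-Yg^+\delta_1g(v,\zeta)+f^+\delta_1f(\pi(Y)v,\zeta)\big]=0\qquad\text{for all }\zeta\in\Hh .
\end{equation}

\emph{Step 2: the choice of $Y$.} The GNS space of every state of $A$ has dimension at least $m$, and the state space is compact. Hence there are $P_1,\dots,P_L\in\Pol$ such that, for every unit vector $v_0$ in every representation $\pi$, some $m$ of the vectors $\pi(P_l)v_0$ have Gram determinant bounded below by a fixed positive constant. Let $\Lambda=\{1,\dots,m\}\times\{1,\dots,L\}$, and let $P\in M_{\Lambda\times m}(\Pol)$ be the matrix with $(\pi(P)v)_{(\beta,l)}=\pi(P_l)v_\beta$. A unit vector $v\in\Hh^m$ has a coordinate of norm at least $m^{-1/2}$. So there is a subset $S=\{s_1,\dots,s_m\}$ of $\Lambda$, depending on $v$, such that the vectors $(\pi(P)v)_{s_\alpha}$ have a dual basis bounded by a constant $C_0$ independent of $\pi$ and $v$.

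Apply Lemma \ref{phases} with $I=\{0\}\cup(\{1,\dots,m\}\times\Lambda)$. Fix $N$ and drop it from the notation. Let $\mathbf W$ be the $m\times\Lambda$ matrix with entries $W_{\alpha,\lambda}$, and put
$$Y=\mathbf W\,xW_0\,P .$$
Its norm is bounded independently of $N$. Take $\pi$, $v$, $e$ from Step 1, and take $S$ as above. Since $W_0$ is unitary, there are $\zeta_1,\dots,\zeta_m\in\Hh$ of norm at most $C_0$ with
$$\ip{\pi(W_0)(\pi(P)v)_{s_\alpha}}{\zeta_\beta}=\begin{cases}1&\text{if }\alpha=\beta,\\0&\text{otherwise.}\end{cases}$$
Let $T\in M_m(M)$ be the matrix whose $\beta$-th column is the bracket in \eqref{relation} at $\zeta=\zeta_\beta$. Since $\delta_1$ annihilates $\mathbf W$ and $W_0$, we have
\begin{equation}\label{T}
T=\mathbf W\,(D+xW_0F)+F',\qquad eT=0,\qquad\tr e\geq\gamma .
\end{equation}
Here $D$ is the $\Lambda\times m$ matrix with entries
$$D_{\lambda\beta}=\delta_1x\big(\pi(W_0)(\pi(P)v)_\lambda,\zeta_\beta\big),$$
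and the $\beta$-th columns of $F$ and $F'$ are, respectively,
$$\delta_1P(v,\zeta_\beta)-Pg^+\delta_1g(v,\zeta_\beta)\qquad\text{and}\qquad f^+\delta_1f(\pi(Y)v,\zeta_\beta).$$
The matrices $D$, $F$, $F'$ have entries in $M_0$, and they lie in norm compact sets that do not depend on $N$. Use the subscript $S$ for the square submatrix formed by the rows $s_1,\dots,s_m$. By Lemma \ref{xy}, either $D_S=1$, or $x$ is diffuse and $D_S=x-\Gamma$ for a scalar matrix $\Gamma$.

\emph{Step 3: the limit.} Pass to a subsequence along which $S$ is constant and $D$, $F$, $F'$ converge in norm. Then \eqref{T} holds in $M_m(M^{\mathcal U})$, where now $D$, $F$, $F'$ denote the limits. They have entries in $M_0$, and $D_S$ has the same form as before. In particular $D_S$ is injective. In the second case this follows by triangularizing $\Gamma$, since $x$ has no eigenvalues.

Put $G=D+xW_0F$. By Lemma \ref{phases}, the $*$-distribution of $D_S+z\,xW_0F_S$ does not depend on $z\in\T$. By Lemma \ref{pencil}, $G_S$ is injective. Next write
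$$T=\operatorname{diag}(W_{1,s_1},\dots,W_{m,s_m})\,G_S+T'.$$
The first summand is injective, and neither $G_S$ nor $T'$ involves the unitaries $W_{\alpha,s_\alpha}$. Multiplying these $m$ unitaries by a common phase does not change the $*$-distribution of $T$. So Lemma \ref{pencil} applies again and shows that $T$ is injective.

An injective element of a finite von Neumann algebra has dense range. This contradicts $eT=0$ and $\tr e\geq\gamma$.
\end{proof}

\subsection{The comparison theorem}

\begin{thm}\label{main}
Assume \textup{(E)} or \textup{(L)}. Then $A$ is simple and has strict comparison with respect to $\tau$, and $\tau$ is its only normalized $2$-quasitrace. In particular, this holds for the $C^*$-algebra generated by any $n\geq2$ self-adjoint operators with bounded conjugate variables.
\end{thm}
\begin{proof}
Let $a,c\in(A\otimes\Kk)_+$ satisfy $d_\tau(a)<d_\tau(c)$, and let $\theta>0$ be so small that $\tr1_{(2\theta,\infty)}(c)>d_\tau(a)$. Choose $m$ and self-adjoint $a',c'\in M_m(\Pol)$ with $\|a-a'\|<\theta$ and $\|c-c'\|<\theta$. If $a,c\in A$, we take $m=1$. Assume for the moment that $A$ has no representation of dimension less than $m$.

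Let $g=g_0(a')$ and $f=f_0(c')$ with $g_0,f_0\in C_c^\infty(\R)$ nonnegative. We require that, on the respective spectra, $g_0$ is positive exactly below $2\theta$ and $f_0$ is positive exactly above $\theta$. The projection $1_{[2\theta,\infty)}(a')$ has zero intersection with $\ker a$, and $1_{(2\theta,\infty)}(c)$ has zero intersection with $1_{(-\infty,\theta]}(c')$. Hence
$$\rk g\geq m-d_\tau(a),\qquad\rk f\geq\tr1_{(2\theta,\infty)}(c)>d_\tau(a).$$
By Proposition \ref{complete}, there are $Y$ and $\epsilon>0$ with $g^2+Y^*f^2Y\geq\epsilon$. The element $h=(a'-2\theta)_+$ satisfies $gh=0$, so $\epsilon h^2\le hY^*f^2Yh$. Therefore
$$(a-3\theta)_+\precsim h\precsim f\precsim(c'-\theta)_+\precsim c .$$

For $m=1$ the assumption on representations is empty. Letting $\theta\to0$, we conclude that $a\precsim c$ whenever $a,c\in A_+$ and $d_\tau(a)<d_\tau(c)$. A nonzero closed ideal of $A$ contains a positive element $c$ with $d_\tau(c)>0$. Since $y$ is diffuse, $1$ is a finite sum of nonnegative continuous functions of $y$, each of rank less than $d_\tau(c)$. They all belong to the ideal, so $A$ is simple. It is also infinite dimensional, so it has no finite dimensional representations. The argument above thus applies for every $m$, and strict comparison follows.

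Finally, let $d$ be the dimension function of a normalized $2$-quasitrace, and let $a\in A_+$. If $d_\tau(a)<k/l$, then $a^{\oplus l}\precsim1^{\oplus k}$, so $d(a)\le k/l$. In the same way, $d_\tau(a)>k/l$ implies $d(a)\geq k/l$. Hence $d=d_\tau$ on $A_+$. The value of the quasitrace at $a$ is $\int_0^\infty d((a-t)_+)\,dt=\tau(a)$.
\end{proof}

Recall that $(A,\tau)$ is \emph{selfless} if $A\ne\C$ and the diagonal embedding of $A$ into some norm ultrapower extends to a trace-preserving embedding of the reduced free product $(A,\tau)*(A,\tau)$. Robert proved in \cite{Rob26} that a simple, unital, infinite dimensional $C^*$-algebra with a unique tracial state, and with strict comparison with respect to it, is selfless. By \cite[Theorem 3.1]{Rob25}, a selfless tracial $C^*$-algebra has stable rank one and the Dixmier property. These two results are used only for the following consequence of Theorem \ref{main}.

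\begin{cor}\label{selfless}
Assume \textup{(E)} or \textup{(L)}. Then $(A,\tau)$ is selfless, and $A$ has stable rank one and the Dixmier property.
\end{cor}

\section{Examples}

Several of our examples rely on the fact that integration by parts survives the addition of free variables. This was observed for conjugate variables in \cite{Voi98}, and it is used for free Stein kernels in \cite{FN17}. We include the proof.

\begin{lem}\label{free}
Let $N_1,N_2$ be free von Neumann subalgebras of a tracial von Neumann algebra. Suppose that \eqref{stein} holds for some derivations $\delta_j$ on a unital algebra $\Pol$ evaluated in $N_1$, with $\xi_i\in N_1$ and $K_{ij}\in N_1\bar\otimes N_1^{op}$. Extend the $\delta_j$ by zero on $N_2$. Then \eqref{stein} holds on the algebraic free product of $\Pol$ and $N_2$.
\end{lem}
\begin{proof}
The free product is spanned by $\Pol$ and the alternating words in centered letters that contain a letter from $N_2$. Such a word lies in the $N_1$-bimodule $L^2(N_1)^\perp$. Each term of its derivative has at least one leg in this bimodule, so it is orthogonal to $L^2(N_1)\otimes L^2(N_1)$. Both sides of \eqref{stein} therefore vanish on such words.
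\end{proof}

In each example below, $n\geq2$, and Theorem \ref{main} and Corollary \ref{selfless} apply.

\begin{ex}[free perturbations]
Let $X'$ have an elliptic free Stein kernel $K$ with drift $\xi$, and let $X$ be any bounded self-adjoint $n$-tuple free from $X'$. Let $\mathcal E$ be the conditional expectation onto $W^*(X+X')$. Applying Lemma \ref{free} to $p(X+X')$, we see that $(\mathcal E\otimes\mathcal E^{op})(K)$ is a free Stein kernel for $X+X'$ with drift $\mathcal E(\xi)$. It is elliptic, because $\mathcal E\otimes\mathcal E^{op}$ is unital and completely positive.

If $S$ is a standard free semicircular family, then $\varepsilon S$ has the bounded conjugate variables $S/\varepsilon$. Hence, for every $X$ free from $S$ and every $\varepsilon>0$, the algebra $C^*(1,X+\varepsilon S)$ is selfless. Nothing is assumed about $C^*(X)$, which may be commutative, finite dimensional or non-exact.
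\end{ex}

\begin{ex}[free Gibbs states and $q$-Gaussians]
If the law of a bounded tuple $X$ is a free Gibbs state for a polynomial potential $V$, then its conjugate variables are the cyclic derivatives of $V$ evaluated at $X$. They are bounded whether or not $V$ is convex. The conjugate variables of finitely many $q$-Gaussians, for $-1<q<1$, are bounded by the work of Miyagawa and Speicher \cite{MS23}. In this case we recover the simplicity and selflessness obtained in \cite{AJW26,KP26}, without using rapid decay.
\end{ex}

\begin{ex}[rough kernels]
Let $h:\R\to\R$ be Lipschitz with $h'\geq\kappa>0$, and let $X'=(h(s_1),\dots,h(s_n))$, where the $s_i$ are free standard semicirculars. The semicircle law $\mu$ satisfies $\int t\,\varphi(t)\,d\mu=\iint\varphi[s,t]\,d\mu\,d\mu$ for Lipschitz $\varphi$. Take $\varphi=p\circ h$ and use Lemma \ref{free}. This shows that the diagonal matrix with entries $h[s_i\otimes1,1\otimes s_i^{op}]$ is an elliptic free Stein kernel for $X'$, with drift $S$. If $h$ is piecewise linear with a corner in $(-2,2)$, then the density of $h(s_i)$ has a jump, and the conjugate variables of $X'$ are unbounded. Example 1 nevertheless applies to $X+X'$ for every $X$ free from $X'$.
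\end{ex}

\begin{ex}[liberated pairs]
Let $B$ and $C$ be separable unital $C^*$-subalgebras of a tracial von Neumann algebra, each containing a diffuse self-adjoint element. If they are free, then Lemma \ref{free} shows that their liberation gradient is zero. This covers $C^*_r(\mathbb F_2)$.

Now let $B$ and $C$ be in arbitrary position. Let $u$ be a unitary, free from $W^*(B,C)$, whose distribution $\mu$ has a H\"older continuous density on $\T$. Let $\delta$ be the derivation with $\delta u=-1\otimes u$ that vanishes on $W^*(B,C)$. For a Laurent polynomial $p$, symmetrization gives
$$\tau\otimes\tau(\delta p(u))=-\int p(z)\left(\mathrm{p.v.}\!\int\frac{z+w}{z-w}\,d\mu(w)\right)d\mu(z),$$
and the inner integral is a bounded function of $z$. Moreover, $\delta(ucu^*)=ucu^*\otimes1-1\otimes ucu^*$ for $c\in C$. By Lemma \ref{free} and a conditional expectation, the pair $(B,uCu^*)$ has a bounded liberation gradient. So $C^*(B,uCu^*)$ is selfless, although $u$ can be chosen arbitrarily close to $1$ in norm.
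\end{ex}

\section{Sharpness of the assumptions}

The boundedness of the drift was used once, to obtain \eqref{weak}. We now show that no integrability condition can replace it. In particular, finite free Fisher information, which makes $W^*(X)$ a factor, does not make $C^*(X)$ simple.

\begin{prop}\label{sharp}
Let $n\geq2$, and let $\Phi:[0,\infty)\to[0,\infty)$ be convex and increasing. There is a bounded self-adjoint $n$-tuple $X$ whose conjugate variables exist in $L^2$ and satisfy $\tau(\Phi(|\xi_i|))<\infty$, and such that $C^*(1,X)$ has a character. This algebra is not simple and has more than one tracial state.
\end{prop}
\begin{proof}
Let $a=\sum_{k\geq1}k^{-1}p_k$, where the $p_k$ are nonzero projections with sum $1$. Choose their traces so that $\tau(a^{-2})$ and $\tau(\Phi(2a^{-2}))$ are finite. Let $s_1,\dots,s_n$ be free standard semicirculars, free from $a$, and put $x_i=as_ia$.

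Let $a_k=\sum_{l\le k}l\,p_l$. By Lemma \ref{free}, $s_i$ is conjugate to the derivative in $s_i$ with coefficients in $W^*(a)$. Applying this to $a_kp(X)a_k$ gives
$$\tau(a_ks_ia_k\,p(X))=\tau\otimes\tau\big(\partial_ip(X)\,(aa_k\otimes aa_k)\big).$$
We have $\|us_iw\|_2=\|u\|_2\|w\|_2$ for $u,w\in W^*(a)$, so $a_ks_ia_k$ converges in $L^2$ to $\eta_i=a^{-1}s_ia^{-1}$. Also $aa_k\to1$ strongly. Hence the conjugate variables of $X$ are $\xi_i=\mathcal E(\eta_i)$, where $\mathcal E$ is the conditional expectation onto $W^*(X)$. The generalized singular numbers \cite{FK86} satisfy $\mu_{2t}(\eta_i)\le2\mu_t(a^{-1})^2$. Since $\Phi$ is convex and increasing,
$$\tau(\Phi(|\xi_i|))\le\tau(\Phi(|\eta_i|))\le2\,\tau(\Phi(2a^{-2}))<\infty .$$

Finally, $\|x_ip_k\|\le2/k$. Any weak$^*$ cluster point of the states $\tau(p_k\,\cdot\,)/\tau(p_k)$ therefore vanishes on every $x_i^2$, and so it is a character of $C^*(1,X)$.
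\end{proof}

\begin{rem}
The lower bound on the kernel cannot be dropped either. C\'ebron, Fathi and Mai \cite{CFM20} observed that every centered tuple has the free Stein kernel
$$K_{ij}=\tfrac12(x_i\otimes1-1\otimes x_i)(x_j\otimes1-1\otimes x_j),$$
with drift $\xi=X$. This kernel is bounded and positive, and it exists in particular for commuting tuples.
\end{rem}

\end{document}
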